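\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\cas}{\mathfrak c}
\newcommand{\sC}{\mathsf C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\1}{\mathbf 1}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\curl}{curl}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

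\title[Two-dimensional gauge theories with matter]{The continuum limit of two-dimensional\\ lattice gauge theories with matter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider lattice gauge theory on the two-dimensional torus, with an arbitrary compact connected structure group, coupled to massive Wilson--Dirac fermions and to a Higgs field with polynomial self-interaction. We prove that it converges as the mesh tends to zero. This holds at all couplings, with explicit counterterms, and the limit is the same for the Wilson and heat kernel actions. In particular, two-dimensional lattice chromodynamics and the non-Abelian lattice Yang--Mills--Higgs model have a unique continuum limit in finite volume. The law of the limiting gauge field is equivalent to the Yang--Mills measure, and its density has moments of all orders.

We also couple the Yang--Mills field to the determinantal linear spanning forest of Kassel and L\'evy. We show that the spectrum of the twisted Laplacian converges after an explicit logarithmic shift, and that, because of this shift, the effect of the forest on the gauge field vanishes in total variation.
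\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}

In this paper, we remove the lattice cutoff from two-dimensional non-Abelian gauge theories in which the gauge field interacts with matter.

Our starting point is the work of Kassel and L\'evy \cite{KL}. For a fixed unitary connection $h$ on a graph, they realize the determinant of the twisted Laplacian $\Delta_h$ as the partition function of a random subspace of $1$-forms, the determinantal linear spanning forest (DLSF). They view this as a step towards probabilistic couplings of matter and gauge fields, and name the case of a Yang--Mills connection as a long-term goal. To couple matter to $h$ is to weight the law of $h$ by the partition function of the matter. The basic question is whether this weight, once normalized, has a limit as the lattice is refined. We answer it in dimension two for the DLSF and for the two standard kinds of matter, Dirac fermions and Higgs fields.

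Without matter, the two-dimensional theory is exactly solvable \cite{Driver,Witten,Levy}, and its independence of the lattice action is known \cite{Driver,CS,DN}. With matter, much is known for the group $\mathrm U(1)$. The lattice Higgs model was treated by Brydges, Fr\"ohlich and Seiler \cite{BFS}, Ba\l aban \cite{Balaban} and King \cite{King}, and electrodynamics by Weingarten and Challifour \cite{WC}. See \cite{CC,BCCKM} for recent approaches. For non-Abelian groups, the two closest works are the following. Klimek and Kondracki \cite{KK} sketched a construction of $\mathrm{SU}(2)$ chromodynamics based on the tightness of the gauge field. Very recently, Bringmann, Cao, Hairer and Zhao \cite{BCHZ} gave the first construction of the Yang--Mills--Higgs measure on the torus, for the quartic potential, as the invariant measure of a renormalized Langevin dynamic. Their construction does not go through the lattice and does not include fermions. To our knowledge, convergence of the non-Abelian lattice theory was open for both kinds of matter.

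\subsection{Gauge fields}

Let $G$ be a compact connected Lie group of positive dimension. We fix an invariant inner product on its Lie algebra $\mathfrak g$, which encodes the coupling constants, and write $|g|$ for the distance from $g$ to the unit. The Casimir operator of a representation $(\pi,V)$ is $\cas_V=-\sum_a\pi(T_a)^2\ge0$, where $(T_a)$ is an orthonormal basis of $\mathfrak g$. We usually omit $\pi$ from the notation.

Set $\T=\R^2/\Z^2$, $\e_n=2^{-n}$ and $\Lambda_n=(\e_n\Z/\Z)^2$. A \emph{connection} $h$ on $\Lambda_n$ assigns an element $h_\mu(x)$ of $G$ to the edge from $x$ to $x+\e_ne_\mu$, and its inverse to the reversed edge. The holonomy $h(\gamma)$ of a path is the ordered product along its edges. By taking holonomies, $h$ induces a connection $h^{(j)}$ on $\Lambda_j$ for each $j\le n$.

An \emph{admissible action} is a sequence $(q_N)$ of continuous probability densities on $G$, invariant under conjugation and inversion, such that, with $\e=\e_N$ and for each unitary representation $(\pi,V)$,
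\begin{equation}\label{eq:adm}
c\,\1_{|g|\le2\e}\le \e^{\dim G}q_N(g)\le Ce^{-c|g|^2/\e^2},\qquad
\int_G\pi(g)q_N(g)\,dg=1-\tfrac12\e^2\cas_V+O_\pi(\e^3).
\end{equation}
The heat kernel at time $\e_N^2$ is admissible. So is Wilson's action $q_N(g)\propto\exp(\e_N^{-2}\,\mathrm{Re}\Tr\pi_0(g))$, by Laplace's method, if $\pi_0$ is faithful and the inner product is $-\Tr\pi_0(X)\pi_0(Y)$. The lattice Yang--Mills measure on $\Lambda_N$ is
\[\P_N(dh)\propto\prod_{\text{plaquettes }P}q_N(h(\partial P))\,dh .\]
For the heat kernel these measures are consistent. Their projective limit $\P$ is the continuum Yang--Mills measure, restricted to dyadic paths.

\subsection{Matter fields}

We identify a function on $\Lambda_n$ with the step function on $\T$ that is constant on the cells $x+[0,\e_n)^2$. This defines integrals, $L^2$ norms and kernels of operators. With $\e=\e_n$, and for $\phi$ with values in a representation of $G$, set
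\[\nabla^h_\mu\phi(x)=\e^{-1}\big(h_\mu(x)\phi(x+\e e_\mu)-\phi(x)\big),\qquad d_h=(\nabla_1^h,\nabla_2^h),\qquad\Delta_h=d_h^*d_h .\]

The fermions are specified by a unitary representation $W$ and a positive definite mass operator $m$ commuting with $G$. This allows any number of flavours. Let $\gamma_1,\gamma_2$ be the two real Pauli matrices. The Wilson--Dirac operator acts on functions with values in $\mathbb C^2\otimes W$ by
\[D_h=\tfrac12\sum_\mu\gamma_\mu\big(\nabla_\mu^h-(\nabla_\mu^h)^*\big)+\tfrac\e2\Delta_h+m .\]
It satisfies $D_h+D_h^*\ge2m$ and is conjugate to $D_h^*$ by $i\gamma_1\gamma_2$. Hence its determinant is real and non-zero, and by increasing $m$ we see that $\det D_h=\det(D_h^*D_h)^{1/2}>0$.

The Higgs field is specified by a real orthogonal representation $V$ and an invariant polynomial $U$ on $V$, whose leading homogeneous part has degree at least $4$ and is positive outside $0$. Either $V$ or $W$ may be zero. For a polynomial $O$ on $V$, define its Wick ordering by
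\[O_n=\exp\big(-\tfrac12\kappa_n\textstyle\sum_i\partial_i^2\big)O,\qquad \kappa_n=\dfrac1{2\pi}\log\dfrac1{\e_n},\]
and set
\[\cH_n(h,\phi)=\tfrac12\big\langle\phi,(\Delta_h-\kappa_n\cas_V)\phi\big\rangle+\int_\T U_n(\phi).\]
After integration of the fermions, the lattice theory is the probability measure
\begin{equation}\label{eq:model}
\mu_N(dh,d\phi)\propto\det D_h\;e^{-\cH_N(h,\phi)}\,d\phi\;\P_N(dh).
\end{equation}

\subsection{The continuum limit}

We observe the matter through covariant block averages, as in \cite{Balaban}. Each $y\in\Lambda_{n+1}$ lies in the cell of a unique $x\in\Lambda_n$. Let $\gamma$ go from $x$ to $y$ in this cell, first horizontally and then vertically, and set $(\iota\phi)(y)=h(\gamma)^{-1}\phi(x)$. This defines a gauge covariant isometry $\iota$ from functions on $\Lambda_n$ to functions on $\Lambda_{n+1}$. Let $\iota_{j,n}$ be the composition of these maps from level $j$ to level $n$.

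Fix $j\ge0$, finitely many invariant polynomials $O^i$ on $V$, and bounded measurable functions $f_i$ on $\T$. For a configuration $(h,\phi)$ on $\Lambda_n$ with $n\ge j$, set
\[\Xi_n=\Big(h^{(j)},\ \iota_{j,n}^*\phi,\ \iota_{j,n}^*D_h^{-1}\iota_{j,n},\ \Big(\int_\T f_i\,O^i_n(\phi)\Big)_i\Big).\]
This vector belongs to a finite-dimensional space that does not depend on $n$. Its entries are the holonomies, the averaged Higgs field, the averaged fermion propagator and the local composite fields. Our main result is the following.

\begin{theorem}\label{thm:main}
Consider the measures \eqref{eq:model} for an admissible action.
\begin{enumerate}[\indent 1.]
\item The law of $\Xi_N$ under $\mu_N$ converges as $N\to\infty$, and the limit does not depend on the action.
\item Let $\hat Z_N$ be the density of the law of $h$ under $\mu_N$ with respect to $\P_N$. Then for all $p<\infty$, we have $\sup_N\|\hat Z_N\|_{L^p(\P_N)}<\infty$.
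\item For the heat kernel action, $\hat Z_N$ converges $\P$-almost surely to a strictly positive limit $\hat Z_\infty$. There is $\eta>0$ such that $\|\hat Z_N-\hat Z_\infty\|_{L^p(\P)}\le C_p\,\e_N^\eta$ for all $p<\infty$.
\end{enumerate}
\end{theorem}

The limits are consistent in $j$. They define a joint law for the holonomies along all dyadic paths and the averages of the matter over all dyadic squares. The correlation functions of the averaged fermions are expectations of minors of the third entry of $\Xi_N$, which is bounded, so they converge too. Chromodynamics is the case where $G=\mathrm{SU}(3)$, $V=0$ and $W$ is a sum of copies of $\mathbb C^3$.

We do not address the infinite volume limit or Euclidean invariance. Nor do we identify the limit, when $W=0$, with the invariant measure of \cite{BCHZ}.

\subsection{Renormalized spectra}

The next theorem shows that the counterterm $\kappa_n\cas_V$ compensates exactly a squared mass created by the gauge field, and that the fermions need no counterterm. For $G=\mathrm U(1)$, a renormalized Laplacian was constructed in the continuum by Morin and Mouzard \cite{MM}.

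\begin{theorem}\label{thm:spec}
Let $V$ be an irreducible representation. For $\P$-almost every $h$ and every $k\ge1$, the $k$-th eigenvalue of $\Delta_{h^{(n)}}-\kappa_n\cas_V$ and the $k$-th singular value of $D_{h^{(n)}}$, counted in increasing order, have finite limits as $n\to\infty$. The operators $D_{h^{(n)}}^{-1}$, extended by zero to the Hilbert inductive limit defined by the maps $\iota$, converge in norm to an operator of infinite rank.
\end{theorem}

\subsection{Forests in a Yang--Mills field}

The DLSF gives to a subspace $\mathsf Q$ of $1$-forms the weight $\det(d_h^*\Pi^{\mathsf Q}d_h)$, where $\Pi^{\mathsf Q}$ is the orthogonal projection. The integral of this weight against the reference measure $\nu$ of \cite{KL} is $\det\Delta_h$. The natural coupling with the gauge field is therefore proportional to $\det(d_h^*\Pi^{\mathsf Q}d_h)\,\nu(d\mathsf Q)\,\P_N(dh)$. It contains no counterterm, and the mass of Theorem \ref{thm:spec} is not compensated.

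\begin{theorem}\label{thm:forest}
Let $V$ be a unitary representation without non-zero invariant vectors. For every admissible action and all $p<\infty$,
\[\Big\|\frac{\det\Delta_h}{\E_N[\det\Delta_h]}-1\Big\|_{L^p(\P_N)}\le C_p\,\big(\log\e_N^{-1}\big)^{-1/11}.\]
\end{theorem}

Thus the coupled model is asymptotic, in total variation, to the model in which one samples a pure Yang--Mills connection and then its DLSF.

\subsection{Organization of the paper}

The scheme of the proof is that of Nelson \cite{Nelson} for scalar fields, applied here to the matter partition function seen as a random variable under $\P_N$. As in \cite{King}, we compare different meshes. We show that, up to a deterministic factor, the partition functions on $\Lambda_n$ and $\Lambda_{n+1}$ have ratio $1+O(\e_n^\eta)$ outside an event of probability $O(\exp(-\e_n^{-\eta}))$. Moment bounds of size $\exp(n^C)$ then suffice to discard this event. No cluster expansion and no global gauge are needed.

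Section \ref{sec:gauge} collects the properties of the gauge field. In Section \ref{sec:local}, we prove the moment bounds, and show that determinants with a large mass are almost deterministic. Section \ref{sec:compare} compares resolvents on consecutive lattices, and this is where the counterterm appears. In Section \ref{sec:matter}, we deduce the comparison of partition functions. The three theorems are proved in Section \ref{sec:conv}.

\section{The lattice Yang--Mills field}\label{sec:gauge}

From now on $n\le N$, with $n<N$ when two levels are compared, and $\e=\e_n$. When only one level is involved we write $h$ for $h^{(n)}$. Statements are made for $n$ larger than a threshold that does not depend on $N$. Constants $C,c>0$ depend on the model and the observables, but not on $n$, $N$, $h$, or the spectral parameters $s,y$. The operators of the trivial connection are written $\nabla_\mu$, $d$, $\Delta_0$, $D_0$. The trace on a fibre is $\tr$ and the full trace is $\Tr$. A length is \emph{dyadic} if it is a power of $2$.

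\subsection{Local independence}

Let $\lambda$ run over the highest weights of $G$, with dimensions $d_\lambda$ and characters $\chi_\lambda$. The operator $\int\pi_\lambda q_N$ is a real scalar $\hat q_\lambda$. We use the classical consequence of Schur orthogonality \cite{Witten}: for a connected oriented surface of genus $\mathsf g$ made of $k$ plaquettes, with boundary holonomies $g_i$, the integral of $\prod_Pq_N(h(\partial P))$ over the inner edges is
\begin{equation}\label{eq:migdal}
\sum_\lambda d_\lambda^{2-2\mathsf g}\,\hat q_\lambda^{\,k}\prod_i\frac{\chi_\lambda(g_i)}{d_\lambda}.
\end{equation}
In particular, $h^{(n)}$ is a lattice Yang--Mills field with plaquette weight $q=q_N^{*4^{N-n}}$.

A \emph{rectangle} will be closed, drawn on $\Lambda_n$, and have sides at most $\frac12$. Its \emph{free measure} is the probability measure $\prod_Pq(h(\partial P))\,dh$, where only its own edges and plaquettes appear. The \emph{lasso} of a plaquette is its boundary, based at the lower left corner of the rectangle by a horizontal and then a vertical segment. Under the free measure, the holonomies of the lassos are independent with law $q$, as one sees in the gauge where the bottom and vertical edges are trivial. The holonomy around a subrectangle of area $a$ has law $q_N^{*a4^N}$.

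\begin{lemma}\label{lem:YM}
\begin{enumerate}[\indent 1.]
\item The restrictions of $h$ to pairwise disjoint rectangles of total area at most $\frac12$ have a joint density at most $C$ with respect to the product of the free measures.
\item For a rectangle $P$ of area $a$, the event $|h(\partial P)|>t\sqrt a$ has probability at most $Ce^{-ct^2}$, under $\P_N$ and under the free measures.
\item For fixed $j$, the law of $h^{(j)}$ under $\P_N$ converges in total variation to its law under $\P$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof $\e=\e_N$. We first claim that
\begin{equation}\label{eq:gap}
1-|\hat q_\lambda|\ge c\min(1,\e^2|\lambda|^2).
\end{equation}
Let $v$ be a unit highest weight vector and $\pm$ the sign of $\hat q_\lambda$, so that $\int|gv\mp v|^2q_N(g)\,dg=2-2|\hat q_\lambda|$. Choose $t$ in the maximal torus with $|t|\le\e$ and $tv=e^{i\min(1,\e|\lambda|)}v$. Square the inequality $|tv-v|\le|gtv\mp v|+|gv\mp v|$ and average it over $|g|\le\e$. The lower bound in \eqref{eq:adm} gives \eqref{eq:gap}.

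We also have $\sum d_\lambda^2\hat q_\lambda^2=\|q_N\|_2^2\le C\e^{-\dim G}$. Let $k=a\e^{-2}$ with $a>0$ fixed. In $\sum d_\lambda^2|\hat q_\lambda|^k$, the terms with $\e|\lambda|>1$ contribute at most $C\e^{-\dim G}e^{-ck}$, and the others are dominated by $d_\lambda^2e^{-ca|\lambda|^2}$. So this sum is bounded in $N$. By \eqref{eq:adm} and dominated convergence, $q_N^{*k}$ converges uniformly to the heat kernel at time $a$, which proves 3.

By \eqref{eq:migdal}, the density in 1 is at most $\sum|\hat q_\lambda|^{4^N/2}$ divided by $\sum\hat q_\lambda^{\,4^N}\ge1$. This proves 1.

For 2, it now suffices to treat a product of $k=a\e^{-2}$ independent variables $g_i$ with law $q_N$, and we may take $N$ large. Let $\pi$ be faithful and $\bar\pi=\int\pi q_N$. This operator commutes with $G$, and $\|\bar\pi^{\pm i}-1\|\le Ca$ for $i\le k$. The martingale $\pi(g_1\cdots g_i)\bar\pi^{-i}$ has increments bounded by $C(|g_i|+\e^2)$, hence conditionally sub-Gaussian at scale $\e$. The Azuma--Hoeffding inequality for such increments and the bound $|g|\le C\|\pi(g)-1\|$ conclude the proof.
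\end{proof}

\subsection{Regular connections}

\begin{definition}
Let $R\ge1$. A connection is \emph{$R$-regular} on $Q\subseteq\T$ if $|h(\partial P)|\le R\sqrt{\mathrm{area}(P)}$ for every rectangle $P\subseteq Q$. If $Q$ is not mentioned, it is $\T$.
\end{definition}

This property is gauge invariant. By Lemma \ref{lem:YM} and a union bound,
\begin{equation}\label{eq:reg}
\P_N(h^{(n)}\text{ is not $R$-regular})\le C16^ne^{-cR^2},
\end{equation}
and the same holds under the free measures. The next lemma is a simple version of the scale-by-scale gauge of Chevyrev \cite{Chevyrev}.

\begin{lemma}\label{lem:gauge}
There is $c_0\in(0,\frac14)$ with the following property. If $h$ is $R$-regular on a lattice square $Q$ of dyadic side $r\le c_0/R$, then after a gauge transformation, $h_\mu(x)=e^{\e A_\mu(x)}$ with $|A_\mu(x)|\le CnR$ on all edges of $Q$.
\end{lemma}

\begin{proof}
We fix the gauge successively on the grids of mesh $r_i=2^{-i}r$ in $Q$, so that the edges of the $i$-th grid have logarithms of norm at most $\alpha_i$. Making three sides of $Q$ trivial gives $\alpha_0=Rr$.

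To refine, choose the gauge at the midpoint of each edge so that the two halves carry half of its logarithm. Consider a cell whose bottom, top, left and right sides, oriented along the axes, have logarithms $a,a',b,b'$. Regularity gives $a+b'-a'-b=O(Rr_i+\alpha_i^2)$. Choose the gauge at the centre so that the left inner horizontal edge has logarithm $(a+a')/4$. Regularity of the two left subcells shows that the two inner vertical edges have logarithm $b/2+(a'-a)/4$, that is, $(b+b')/4$, up to $O(Rr_i+\alpha_i^2)$. The lower right subcell then gives $(a+a')/4$ for the last edge, with the same error. Thus we can take
\[\alpha_{i+1}=\tfrac12\alpha_i+C_1(Rr_i+\alpha_i^2),\qquad C_1\ge1 .\]
If $c_0$ is small, an induction gives $\alpha_i\le4C_1(i+1)Rr_i$ and $\alpha_i^2\le Rr_i$. In particular, all the logarithms stay small, which justifies the expansions.
\end{proof}

\section{Local estimates on determinants}\label{sec:local}

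In this section $K_h=\cD^*\cD$, where $\cD$ is either $d_h$, or $D_h$ with a scalar mass. Here and in Section \ref{sec:compare}, real representations are complexified. The operator $K_h$ has range at most $2\e$, and its spectrum lies in $[0,\lambda_*]$ with $\lambda_*=C\e^{-2}$. For the trivial connection, the symbol of $D_0^*D_0=D_0D_0^*$ is the scalar
\[\e^{-2}\sum_\mu\sin^2(\e\xi_\mu)+\Big(m+\e^{-1}\sum_\mu(1-\cos\e\xi_\mu)\Big)^2\ \ge\ \e^{-2}\sum_\mu(2-2\cos\e\xi_\mu).\]
Hence $K_0\ge\Delta_0$ in both cases. Set $\Gamma_s(x)=(K_h+s)^{-1}(x,x)$. For the trivial connection this is a scalar $\Gamma_s^0$, and
\begin{equation}\label{eq:free}
\Gamma_s^0\le C\min(n,\e^{-2}s^{-1})\qquad\text{for }s\ge1.
\end{equation}
We will study the density of the logarithm of the determinant,
\[\cL_s(x)=\tr\big[\log(K_h+s)-\log(K_0+s)\big](x,x)=-\int_s^\infty\tr\big(\Gamma_t(x)-\Gamma_t^0\big)\,dt .\]

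\subsection{Large masses}

\begin{proposition}\label{prop:local}
Let $r\in[n^2\e,\frac12]$ be dyadic, let $Q$ be the square of side $r$ centred at $x\in\Lambda_n$, and let $s\ge n^4r^{-2}$.
\begin{enumerate}[\indent 1.]
\item Modifying $h$ outside $Q$ changes $\Gamma_s(x)$ by at most $\e^4s^{-2}$ in norm.
\item If $h$ is $R$-regular on $Q$ and $rR\le c_0$, then $\|\Gamma_s(x)\|\le Cn$ and
\[\|\Gamma_s(x)-\Gamma_s^0\|\le Cn^2Rs^{-1/2},\qquad s\,\big|\tr(\Gamma_s(x)-\Gamma_s^0)\big|+|\cL_s(x)|\le Cn^4R^2 .\]
\end{enumerate}
\end{proposition}

\begin{proof}
1. We use polynomial approximation, as in \cite{DMS}. Let $T_k$ be the Chebyshev polynomial of degree $k=\lfloor r/8\e\rfloor$. The function
\[u\mapsto\frac1{u+s}\Big(1-\frac{T_k(1-2u/\lambda_*)}{T_k(1+2s/\lambda_*)}\Big)\]
is a polynomial of degree $k-1$. Its value on $K_h$ has a kernel at $(x,x)$ that depends only on $h$ in $Q$, and differs from $\Gamma_s(x)$ by at most $\e^{-2}s^{-1}/T_k(1+2s/\lambda_*)$. Since $T_k(1+2u)\ge\frac12u(1+\sqrt u)^{k-2}$ for $u\ge0$, we have $T_k(1+2s/\lambda_*)\ge c\,\e^2s\,e^{cn^2}$. The assertion follows.

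2. By 1, Lemma \ref{lem:gauge} and gauge covariance, we may assume that $h=e^{\e A}$ on the whole torus, with $|A|\le a=CnR\le\sqrt s$. Let $\cD_t$ be the operator of the connection $e^{t\e A}$, and $\sC_t=(\cD_t^*\cD_t+s)^{-1}$. We have
\[\|\cD_t\|\le C\e^{-1},\quad\|\cD_t'\|\le Ca,\quad\|\cD_t''\|\le C\e a^2,\quad\|\cD_t\sC_t^{1/2}\|\le1,\quad\|\sC_t^{1/2}\|\le s^{-1/2}.\]
Differentiating the inverse twice gives the inequalities between self-adjoint operators
\[\pm\sC_t'\le Cas^{-1/2}\,\sC_t,\qquad\pm\sC_t''\le Ca^2s^{-1}\,\sC_t .\]
The first one gives $\tr\sC_t(x,x)\le C\Gamma_s^0$ for $t\in[0,1]$, and then, with \eqref{eq:free}, the two bounds in norm.

The operators $\cD_0$ and $\sC_0$ are real matrices tensored with the identity of the representation. Hence $\tr\sC_0'(x,x)$ is a real linear combination of the purely imaginary numbers $\tr A_\mu(y)$. It is also real, so it vanishes. Taylor's formula gives $|\tr(\Gamma_s(x)-\Gamma_s^0)|\le Ca^2s^{-1}\Gamma_s^0$. We conclude with \eqref{eq:free}, which also implies $\int_1^\infty\Gamma_t^0\,dt/t\le Cn^2$.
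\end{proof}

\subsection{A priori bounds}

For $y\ge0$, set $\cZ_y=\det(K_h+y)/\det(K_0+y+1)$.

\begin{proposition}\label{prop:apriori}
\begin{enumerate}[\indent 1.]
\item For all $p\ge1$, we have $\E_N[\cZ_y^p]\le\exp(C_pn^{12})$.
\item If $h$ is $n$-regular and $K_h+y\ge y_0>0$, then $|\log\cZ_y|\le C(y_0)\,n^{15}$.
\end{enumerate}
\end{proposition}

We will use the following \emph{tiling at scale $r$}, for small dyadic $r$. Partition $\T$ into half-open boxes $b$ of side $r$, and let $Q_b$ be the closed square of side $3r$ concentric with $b$. Sorting the boxes by their coordinates modulo $8$ gives $64$ classes. In each class the $Q_b$ satisfy the assumption of Lemma \ref{lem:YM}.1.

\begin{proof}
1. We may assume $K_h+y>0$. Write $\log\cZ_y=\int_\T\varrho$, where
\[\varrho(x)=\tr[\log(K_h+y)-\log(K_0+y+1)](x,x).\]
We always have $\varrho\le Cn\e^{-2}$, which settles bounded values of $n$.

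Tile at a scale $r_0\in[n^{-3},2n^{-3})$. Let $R_b$ be the least $R\ge1/r_0$ such that $h$ is $R$-regular on $Q_b$. We claim that $\varrho\le Cn^5R_b^2$ on $b$. Let $r$ be the largest dyadic number with $r\le c_0/R_b$. If $r<n^2\e$, the claim follows from the trivial bound. Otherwise, set $w=n^4r^{-2}\le Cn^4R_b^2$. Since $\log(K_h+y)\le\log(K_h+y+w)$,
\[\varrho(x)\le\cL_{y+w}(x)+Cw\,\Gamma^0_1\le Cn^5R_b^2\]
by Proposition \ref{prop:local} and \eqref{eq:free}. This proves the claim, and therefore $\log\cZ_y\le Cn^{-1}\sum_bR_b^2$.

By \eqref{eq:reg}, for $c$ small, $e^{cR_b^2}$ has mean at most $e^{Cn^6}$ under the free measure of $Q_b$. There are at most $n^6$ boxes. For $n$ large in terms of $p$, H\"older's inequality over the $64$ classes and Lemma \ref{lem:YM}.1 give the result.

2. Take $w=n^7$. Proposition \ref{prop:local} applies at all points with $R=n$, $r$ of order $1/n$ and $s=y+w$. It gives $|\int\cL_{y+w}|\le Cn^6$ and
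\[0\le\log\frac{\det(K_h+y+w)}{\det(K_h+y)}\le w\Tr(K_h+y)^{-1}\le Cw^2\Tr(K_h+y+w)^{-1}\le Cn^{15}.\]
The corresponding ratio of free determinants is bounded by \eqref{eq:free}.
\end{proof}

\subsection{Concentration}

From now on we set
\[R=R_n=2^{\eta n},\]
where $\eta\in(0,\frac1{100})$ will be subject to finitely many upper bounds. An event holds \emph{overwhelmingly} if its complement has $\P_N$-probability at most $Ce^{-R}$. For example, $h^{(n+1)}$ is overwhelmingly $R$-regular. Deterministic numbers may depend on $n$, $N$ and the spectral parameters.

\begin{proposition}\label{prop:conc}
Let $s\ge R^{11}$. At level $n$ and at level $n+1$, each of the variables $\log\det(K_h+s)$ and $s\Tr(K_h+s)^{-1}$ is overwhelmingly within $1/R$ of a deterministic number.
\end{proposition}

\begin{proof}
Tile at a scale $r\in[R^{-5},2R^{-5})$. Up to a constant, the variable is $\sum_bX_b$, where $X_b$ is the integral over $b$ of $\cL_s$ or of $s\tr(\Gamma_s-\Gamma_s^0)$. By Proposition \ref{prop:local}, modifying $h$ outside $Q_b$ changes $X_b$ by at most $C\e^4r^2$, and $|X_b|\le\alpha=Cn^4R^2r^2$ if $h$ is $R$-regular.

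Let $\tilde X_b$ be the infimum of $X_b$ over all modifications of $h$ outside $Q_b$, truncated to $[-\alpha,\alpha]$. It depends only on $h$ in $Q_b$, and $\sum_b|X_b-\tilde X_b|\le C\e^4$ if $h$ is $R$-regular. By Hoeffding's inequality and Lemma \ref{lem:YM}.1, the sum of the $\tilde X_b$ over one class is within $R\alpha/r\le Cn^4R^{-2}$ of a deterministic number, except with probability $Ce^{-R^2/2}$. It remains to add the $64$ classes.
\end{proof}

\section{Comparison of consecutive lattices}\label{sec:compare}

The superscripts $-$ and $+$ now refer to $(\Lambda_n,h^{(n)})$ and $(\Lambda_{n+1},h^{(n+1)})$, with meshes $\e^-=\e$ and $\e^+=\e/2$. A formula without superscripts holds at both levels. We assume that the mass $m$ and the Casimir operator $\cas_V=\cas$ are scalars, since the general case is a direct sum of such cases. Set
\[\beta=\cas\,(\kappa_{n+1}-\kappa_n)=\frac{\cas\log2}{2\pi}.\]
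We write $X\lesssim Y$, or $X=\tilde O(Y)$, if $|X|\le CR^{C'}Y$ with an exponent $C'$ independent of $\eta$. In particular, every power of $n$ is $\tilde O(1)$.

\subsection{The good event}

Set $\sigma=2^{-\lfloor n/30\rfloor}$ and
\[\ell_1=\e\sigma^{-2},\quad M^{-1}=\e\sigma^{-3},\quad\ell_2=\e\sigma^{-4},\quad\ell_3=\e\sigma^{-13},\quad J^{-1}=\sigma^{2/5},\quad\ell_4=\sigma^{1/5}.\]
These lengths are in increasing order, and $\ell_3\le\sigma^{17}$. We use two standard estimates for the continuous-time simple random walk on the discrete torus:
\begin{equation}\label{eq:heat}
\|\nabla_\mu e^{-t\Delta_0}\|_{L^\infty\to L^\infty}\le\frac C{\sqrt{t+\e^2}},\qquad e^{-t\Delta^\pm_0}(x,x)=(\e^\pm)^{-2}\,\mathsf p\big(t/(\e^\pm)^2\big)+O(1).
\end{equation}
Here $\mathsf p(u)=\frac1{4\pi u}+O(u^{-2})$ is the return probability on $\Z^2$. The operator $\Theta=\int_0^{\ell_2^2}e^{-t\Delta_0}dt$ has a kernel $\Theta(x-y)$ which satisfies
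\begin{equation}\label{eq:theta}
\begin{gathered}
0\le\Theta(x)\le\Theta(0)\le Cn,\qquad\int\Theta=\ell_2^2,\qquad\int|x|\,\Theta(x)\,dx\le C\ell_2^3,\\
\Theta^+(0)-\Theta^-(0)=\int_{\sigma^{-8}}^{4\sigma^{-8}}\mathsf p(u)\,du+O(\ell_2^2)=\frac{\log2}{2\pi}+O(\sigma).
\end{gathered}
\end{equation}

Partition $\T$ into boxes $b$ of side $\ell_3$. For a lattice point $x\in b$, let $g_x$ be the holonomy, acting on $V$, of the lasso in $\bar b$ of the plaquette with lower left corner $x$. At each of the two levels, set
\[\zeta_x=\frac{g_x-g_x^{-1}}{2\e^\pm},\qquad Y_b^\pm=\Big(\frac{\e^\pm}{\ell_3}\Big)^2\sum_{x,y\in b}\Theta^\pm(x-y)\,\zeta_x\zeta_y .\]
Let $\cE_n$ be the event that $h^{(n+1)}$ is $R$-regular and that $\|Y_b^\pm+\cas\,\Theta^\pm(0)\|\le\sigma$ for all $b$ and both signs. Gauge transformations conjugate $Y_b^\pm$, so $\cE_n$ is gauge invariant. When several representations are involved, we intersect the corresponding events.

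\begin{lemma}\label{lem:good}
The event $\cE_n$ holds overwhelmingly.
\end{lemma}

\begin{proof}
Under the free measure of $\bar b$, the $\zeta_x$ are independent, centred by symmetry, and uniformly sub-Gaussian by Lemma \ref{lem:YM}.2. Raising \eqref{eq:adm} to a power gives $\E[g_x]=1-\frac12(\e^\pm)^2\cas+O(\e^3)$. Since $\frac14(g-g^{-1})^2=g+g^{-1}-2+O(|g|^4)$, we get $\E[\zeta_x^2]=-\cas+O(\e)$. Hence $\E[Y_b]=-\cas\,\Theta(0)+O(n\e)$.

By polarization, each entry of $Y_b$ is a combination of boundedly many quadratic forms in independent, centred, sub-Gaussian real variables. By \eqref{eq:theta}, their matrix has Hilbert--Schmidt norm at most $\alpha=\sqrt{\Theta(0)}\,\ell_2/\ell_3\le C\sqrt n\,\sigma^9$. The Hanson--Wright inequality \cite{RV} states that such a form deviates from its mean by more than $t\ge\alpha$ with probability at most $2e^{-ct/\alpha}$. We take $t=c\sigma$, and conclude with Lemma \ref{lem:YM}.1, a union bound and \eqref{eq:reg}.
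\end{proof}

The rest of the section is deterministic and proves the following result. We write $D^\pm$ and $\Delta^\pm$ for the twisted operators, and set $\delta=\frac1{200}$.

\begin{proposition}\label{prop:compare}
If $\eta$ is small enough, then on $\cE_n$,
\begin{align}
\big\|(D^+)^{-1}-\iota(D^-)^{-1}\iota^*\big\|&\le C\e^\delta,\label{eq:compD}\\
\big\|(\Delta^++y)^{-1}-\iota(\Delta^-+y+\beta)^{-1}\iota^*\big\|&\le C\e^\delta\qquad\text{for all }y\ge1.\label{eq:compL}
\end{align}
If $\cas>0$, then $\Delta^+\ge\beta/2$ on $\cE_n$, and \eqref{eq:compL} holds for all $y\ge0$.
\end{proposition}

\subsection{Reduction to a small square}

It is enough to prove that, for all $\phi$ on $\Lambda_n$ and $\psi$ on $\Lambda_{n+1}$,
\begin{align}
|\langle\psi,\iota D^-\phi\rangle-\langle(D^+)^*\psi,\iota\phi\rangle|&\lesssim\sigma^{1/5}\|(D^+)^*\psi\|\,\|D^-\phi\|,\qquad\|d_h\psi\|\lesssim\|(D^+)^*\psi\|,\label{eq:formD}\\
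|\langle\psi,\iota(\Delta^-+\beta)\phi\rangle-\langle\Delta^+\psi,\iota\phi\rangle|&\lesssim\sigma^{1/5}\|(\Delta^++1)\psi\|\,\|(\Delta^-+1)\phi\|.\label{eq:formL}
\end{align}
Indeed, let $L^\pm$ be the operators inverted in \eqref{eq:compD} or \eqref{eq:compL}. We have
\begin{equation}\label{eq:resid}
\big\langle(L^+)^*\psi,\big((L^+)^{-1}\iota-\iota(L^-)^{-1}\big)L^-\phi\big\rangle=\langle\psi,\iota L^-\phi\rangle-\langle(L^+)^*\psi,\iota\phi\rangle,
\end{equation}
so that $\|(L^+)^{-1}\iota-\iota(L^-)^{-1}\|\lesssim\sigma^{1/5}$. Moreover,
\[\|(1-\iota\iota^*)\psi\|\le\|\psi-\iota(\psi|_{\Lambda_n})\|\le C\e\|d_h\psi\|,\]
which gives $\|(L^+)^{-1}(1-\iota\iota^*)\|\lesssim\e$ by taking adjoints. As $\sigma^{1/5}\le2\e^{1/150}$, we obtain \eqref{eq:compD} and \eqref{eq:compL} for small $\eta$. If $\cas>0$, then \eqref{eq:compL} with $y=1$ gives $\Delta^+\ge\beta/2$. The operators $(\Delta^\pm+1)(L^\pm)^{-1}$ are then bounded uniformly in $y\ge0$, and the same argument applies.

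Let $r$ be the largest dyadic number with $r\le c_0/R$. Take a smooth partition of unity made of $O(r^{-2})$ functions $\theta$, with supports of diameter at most $r/10$ and $k$-th derivatives $O(r^{-k})$. By the Leibniz rule, multiplication by $\theta$ has norm $\tilde O(1)$ for each of the norms on the right of \eqref{eq:formD} and \eqref{eq:formL}. The bilinear forms on the left vanish if the supports of $\phi$ and $\psi$ are more than $4\e$ apart. We may therefore assume that $\phi$ and $\psi$ are supported in the middle half of a square $Q$ of side $r$ drawn on $\Lambda_n$.

Put $h^{(n+1)}$ in the gauge of Lemma \ref{lem:gauge} on $Q$, and replace it by $1$ on all other edges. This affects neither side of the inequalities. The two connections now have the form $e^{\e^\pm A^\pm}$ on the whole torus, where we regard $A^\pm_\mu$ as skew-adjoint matrices, and
\begin{equation}\label{eq:A}
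\|A^\pm\|_\infty\lesssim1,\qquad A_\mu^-(x)=\tfrac12\big(A_\mu^+(x)+A_\mu^+(x+\e^+e_\mu)\big)+\tilde O(\e)\quad\text{for }x\in\Lambda_n .
\end{equation}
The map $\iota$ is within $\tilde O(\e)$ of the inclusion of step functions, by which we replace it.

\subsection{Weak closeness of the connections}

The translations $\tau_\mu^\pm$ by $\e^\pm e_\mu$ act on all of $L^2(\T)$. So do all our lattice operators, and those with constant coefficients are Fourier multipliers. Note that
\begin{equation}\label{eq:nabla}
\nabla_\mu^-=\tfrac12(1+\tau_\mu^+)\nabla_\mu^+=\nabla_\mu^++\tfrac\e4(\nabla_\mu^+)^2,\qquad\|d^+\phi\|\le2\|d^-\phi\|\quad\text{for $\phi$ on }\Lambda_n.
\end{equation}
Let $\Pi_k$ be the projection on the frequencies $|\xi|\le k$. A function $u$ on either lattice satisfies $\|u(\cdot+y)-u\|\le C(|y|+\e)\|du\|$ for all $y\in\R^2$. Averaging the square of this inequality over $|y|\le1/k$ gives
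\begin{equation}\label{eq:high}
\|(1-\Pi_k)u\|\le C(k^{-1}+\e)\|du\| .
\end{equation}

\begin{lemma}\label{lem:weak}
We have $\|\Pi_{2M}(A^+-A^-)\|\lesssim\sigma$.
\end{lemma}

\begin{proof}
Consider a horizontal rectangle of size $\ell_1\times\e^+$ in $Q$. Expanding its holonomy and using regularity, we see that the means of $A_1^+$ along its two long sides differ by $\tilde O(\sqrt{\e/\ell_1}+\e/\ell_1+\ell_1)=\tilde O(\sigma)$. The same holds in the other direction.

Partition $\T$ into boxes of side $\ell_1$, and let $E$ be the projection on functions constant on the boxes. By the previous paragraph and \eqref{eq:A}, $E(A^+-A^-)=\tilde O(\sigma)$ on the boxes inside $Q$. It vanishes on the boxes away from $Q$, and the remaining boxes have total area $O(\ell_1)$. Thus $\|E(A^+-A^-)\|\lesssim\sigma$. Finally, Poincar\'e's inequality on the boxes gives $\|\Pi_{2M}(1-E)\|\le CM\ell_1=C\sigma$.
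\end{proof}

Let us call a matrix-valued function $X$ \emph{weakly small} if $\|X\|_\infty\lesssim1$ and its Fourier coefficients are $\tilde O(\sigma)$ for $|\xi|\le2J$. Thus $A_\mu^+-A_\mu^-$ is weakly small.

\begin{lemma}\label{lem:product}
If $X$ is weakly small and $u,v$ are lattice functions with $\|u\|,\|v\|\lesssim1$ and $\|du\|,\|dv\|\lesssim\ell_4^{-1}$, then $|\langle u,Xv\rangle|\lesssim\sigma^{1/5}$.
\end{lemma}

\begin{proof}
By \eqref{eq:high}, replacing $u,v$ by $\Pi_Ju,\Pi_Jv$ costs $\tilde O(1/J\ell_4)$. Moreover, $\|\Pi_JX\Pi_J\|\lesssim J^2\sigma$. Both $1/J\ell_4$ and $J^2\sigma$ equal $\sigma^{1/5}$.
\end{proof}

\subsection{The Dirac operator}

Since $\e\Delta_h=-\sum_\mu(\nabla^h_\mu+(\nabla^h_\mu)^*)$, we have
\[D_h=m+\tfrac12\sum_\mu\big((\gamma_\mu-1)\nabla_\mu^h-(\gamma_\mu+1)(\nabla_\mu^h)^*\big),\qquad\nabla_\mu^h=\nabla_\mu+A_\mu\tau_\mu+\tilde O(\e).\]
Normalize $\|D^-\phi\|=\|(D^+)^*\psi\|=1$, so that $\|\phi\|,\|\psi\|\le1/m$. As $\|D_h-D_0\|\lesssim1$ and $D_0^*D_0=D_0D_0^*\ge\Delta_0$, we get $\|d\phi\|,\|d\psi\|\lesssim1$. This proves the second inequality of \eqref{eq:formD}.

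By \eqref{eq:nabla} and one summation by parts, $\langle\psi,(D_0^--D_0^+)\phi\rangle=\tilde O(\e)$. In the other terms, each translation acts on $\phi$ or on $\psi$, and can be removed at a cost $\tilde O(\e)$. Hence
\[\langle\psi,(D^--D^+)\phi\rangle=\sum_\mu\langle\psi,\gamma_\mu(A_\mu^--A_\mu^+)\phi\rangle+\tilde O(\e),\]
and Lemma \ref{lem:product} completes the proof of \eqref{eq:formD}.

\subsection{The Laplacian}

Set $\sC^+=(\Delta^++1)^{-1}$ and $\sC^-=(\Delta^-+\beta\1_Q+1)^{-1}$. By \eqref{eq:resid}, the bound \eqref{eq:formL} for functions supported in the middle of $Q$ follows from
\begin{equation}\label{eq:goal}
\|(\sC^+-\sC^-)f\|\lesssim\sigma^{1/5}\|f\|\qquad\text{for all $f$ on }\Lambda_n .
\end{equation}

We first move each connection close to the Coulomb gauge. At each level, set
\[\chi=\int_0^{\ell_4^2}e^{-t\Delta_0}d^*\!A\,dt,\qquad B=A-d\chi,\qquad\text{so that}\quad d^*B=e^{-\ell_4^2\Delta_0}d^*\!A .\]
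By \eqref{eq:heat},
\begin{equation}\label{eq:B}
\|\chi\|_\infty\lesssim\ell_4,\qquad\|B\|_\infty\lesssim1,\qquad\|d^*B\|_\infty\lesssim\ell_4^{-1}.
\end{equation}
The map $A\mapsto B$ is the multiplier $1-(1-e^{-\ell_4^2|z|^2})zz^*/|z|^2$, where $z\in\mathbb C^2$ is the symbol of $d$. For $|\xi|\le2M$, we have $z=i\xi+O(\e|\xi|^2)$ at both levels, so the two multipliers differ by $O(\e M)$. Lemma \ref{lem:weak} gives
\begin{equation}\label{eq:Bweak}
\|\Pi_{2M}(B^+-B^-)\|\lesssim\sigma .
\end{equation}

The gauge transformation $e^\chi$ is $1+\tilde O(\ell_4)$, and it turns $e^{\e^\pm A}$ into $e^{\e^\pm B}+\tilde O(\e\ell_4)$. Now, for any $S\ge1$,
\[\|(\cD_1^*\cD_1+S)^{-1}-(\cD_2^*\cD_2+S)^{-1}\|\le2\|\cD_1-\cD_2\|,\]
by the resolvent identity and $\cD_2^*\cD_2-\cD_1^*\cD_1=\cD_1^*(\cD_2-\cD_1)+(\cD_2-\cD_1)^*\cD_2$. Replacing $A^\pm$ by $B^\pm$ therefore changes $\sC^\pm$ by $\tilde O(\ell_4)=\tilde O(\sigma^{1/5})$. It suffices to prove \eqref{eq:goal} after this replacement, which we now make in $\Delta^\pm$ and $\sC^\pm$.

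Let $f$ and $g$ be unit vectors on $\Lambda_n$ and $\Lambda_{n+1}$, and set $\phi=\sC^-f$ and $\psi=\sC^+g$. Their $L^2$ norms, and those of $d\phi$ and $d\psi$, are $\tilde O(1)$. Expanding the exponentials gives, in operator norm,
\[\Delta^\pm=\Delta_0-\sum_\mu(1+\tau_\mu^{-1})B_\mu\nabla_\mu+(d^*B)+\tilde O(1).\]
By \eqref{eq:B}, we get $\|\Delta_0\phi\|,\|\Delta_0\psi\|\lesssim\ell_4^{-1}$. The same bound holds for all second differences of $\phi$ and $\psi$, each on its own lattice.

We have $\langle g,(\sC^+-\sC^-)f\rangle=\langle\psi,(\Delta^-+\beta\1_Q)\phi\rangle-\langle\Delta^+\psi,\phi\rangle$. Summing by parts in $L^2(\T)$ and using \eqref{eq:nabla},
\[\langle\psi,\Delta^-\phi\rangle=\sum_\mu\langle\nabla_\mu^+\psi+B_\mu^-\psi,\ \nabla_\mu^-\phi+B_\mu^-\phi\rangle+\tilde O(\e/\ell_4).\]
In the other term, we replace $\phi$ by $\tilde\phi=\frac14(1+\tau_1^+)(1+\tau_2^+)\phi$. We have $\|\tilde\phi-\phi\|\lesssim\e$ and, by \eqref{eq:nabla}, $\|\nabla_\mu^+\tilde\phi-\nabla_\mu^-\phi\|\lesssim\e/\ell_4$. Since $\|\Delta^+\psi\|\le1$,
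\[\langle\Delta^+\psi,\phi\rangle=\sum_\mu\langle\nabla_\mu^+\psi+B_\mu^+\psi,\ \nabla_\mu^-\phi+B_\mu^+\phi\rangle+\tilde O(\e/\ell_4).\]
In the difference, the terms without $B$ cancel. The terms linear in $B$ are $\tilde O(\sigma^{1/5})$, by \eqref{eq:Bweak} and Lemma \ref{lem:product}. As $B_\mu$ is skew-adjoint, what remains is $\langle\psi,X\phi\rangle$, where
\[X=\beta\1_Q+B^+\!\cdot B^+-B^-\!\cdot B^-,\qquad B\cdot B'=B_1B_1'+B_2B_2' .\]
By Lemma \ref{lem:product}, the next lemma completes the proof of \eqref{eq:goal}, and of Proposition \ref{prop:compare}.

\subsection{The counterterm}

\begin{lemma}
The function $X$ is weakly small.
\end{lemma}

\begin{proof}
Let $\mathsf e(x)=e^{-i\xi\cdot x}$ with $|\xi|\le2J$, and $\Phi=\curl B=\nabla_1B_2-\nabla_2B_1$. Note that $\Phi=\curl A$. On $1$-forms, $1=e^{-\ell_2^2\Delta_0}+d\,\Theta\,d^*+\curl^*\Theta\curl$. Accordingly,
\[\int\mathsf e\,B\cdot B=\int\mathsf e\,B\cdot e^{-\ell_2^2\Delta_0}B+\int\mathsf e\,B\cdot d\Theta d^*B+\int\curl(\mathsf eB)\,\Theta\Phi .\]

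In the first integral, \eqref{eq:heat} and \eqref{eq:high} allow us to apply $\Pi_M$ to the last factor, at a cost $\tilde O(1/M\ell_2)=\tilde O(\sigma)$. The integral then depends only on $\Pi_{2M}B$. The symbols of the two heat operators differ by $O(\e M)$ for frequencies below $M$. By \eqref{eq:Bweak}, the first integrals at the two levels differ by $\tilde O(\sigma)$.

By \eqref{eq:heat}, $\nabla_\mu\Theta$ has norm at most $C\ell_2$ on $L^\infty$. Hence the second integral is $\tilde O(\ell_2/\ell_4)$, and $\|\Theta\Phi\|_\infty\lesssim\ell_2$. Since $\curl(\mathsf eB)=\mathsf e\Phi+\tilde O(J)$, the third integral is
\[\iint\mathsf e(x)\,\Phi(x)\,\Theta(x-y)\,\Phi(y)\,dx\,dy+\tilde O(J\ell_2).\]
Both errors are $\tilde O(\sigma)$.

We evaluate the double integral on the boxes $b$ of side $\ell_3$, using $\|\Phi\|_\infty\lesssim\e^{-1}$ and $\e^{-2}\int\Theta=\sigma^{-8}$. By the first moment bound in \eqref{eq:theta}, the pairs $x,y$ in different boxes contribute $\tilde O(\sigma^{-8}\ell_2/\ell_3)=\tilde O(\sigma)$. Replacing $\mathsf e$ by its mean on each box costs $\tilde O(\sigma^{-8}J\ell_3)$. The boxes whose closure meets $\partial Q$ contribute $\tilde O(\sigma^{-8}\ell_3)$, and $\Phi$ vanishes on the other boxes outside $Q$.

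On a box inside $Q$, the connection $e^{\e^\pm A}$ is a gauge transform of the original one. Its plaquette holonomies are $1+(\e^\pm)^2\Phi+\tilde O(\e^2)$, and its holonomies along the stems of the lassos are $1+\tilde O(\ell_3)$. Hence $\Phi(x)=\zeta_x/\e^\pm+\tilde O(\ell_3/\e)$. The box therefore contributes $(Y_b+\tilde O(\sigma^{-8}\ell_3))\int_b\mathsf e$.

As $\ell_3\le\sigma^{17}$, all these errors are $\tilde O(\sigma)$. By definition of $\cE_n$, the double integral is $-\cas\,\Theta^\pm(0)\int_Q\mathsf e+\tilde O(\sigma)$. Finally,
\[\int\mathsf eX=\Big(\beta-\cas\big(\Theta^+(0)-\Theta^-(0)\big)\Big)\int_Q\mathsf e+\tilde O(\sigma)=\tilde O(\sigma)\]
by \eqref{eq:theta}.
\end{proof}

\section{Partition functions of the matter fields}\label{sec:matter}

\subsection{Determinants}

\begin{proposition}\label{prop:det}
Let $L^\pm=(D^\pm)^*D^\pm$, or let $L^+=\Delta^++y$ and $L^-=\Delta^-+y+\beta$ with $y$ as in Proposition \ref{prop:compare}. Then $\log\det L^+-\log\det L^-$ is overwhelmingly within $C/R$ of a deterministic number.
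\end{proposition}

\begin{proof}
Set $w=R^{11}$ and $\Psi(u)=\frac{wu}{1+wu}-\log(1+wu)$. Then $\Psi(0)=0$, $|\Psi'(u)|\le w^2u$, and
\[\log\det L=\log\det(L+w)-w\Tr(L+w)^{-1}+\Tr\Psi(L^{-1}).\]
At both levels, Proposition \ref{prop:conc} applies to the first two terms.

For the third, we work on $\cE_n$, where $L^\pm\ge c$. By Proposition \ref{prop:compare} and $\iota^*\iota=1$, we have $\|(L^+)^{-1}-\iota(L^-)^{-1}\iota^*\|\le C\e^\delta$ in both cases. By the min-max principle, the ordered eigenvalues of $(L^+)^{-1}$ and those of $(L^-)^{-1}$, completed by zeros, differ by at most $C\e^\delta$. Moreover, $\Tr L^{-1}\le Cw\Tr(L+w)^{-1}\le Cwn$ by Proposition \ref{prop:local}. The third terms thus differ by at most $Cw^3n\,\e^\delta$, which is less than $1/R$ if $\eta$ is small.
\end{proof}

\subsection{Coupling of the Gaussian fields}

We return to the real representation $V$ of the Higgs field. Set $w=2R^{11}$, $\kappa^-=\kappa_n$, $\kappa^+=\kappa_{n+1}$, and
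\[L^\pm=\Delta^\pm-\kappa^\pm\cas_V+w,\qquad\sC^+=(L^+)^{-1},\qquad\sC^-=\iota(L^-)^{-1}\iota^* .\]
On each irreducible summand, $L^\pm$ is a pair as in Proposition \ref{prop:det}, with $R^{11}\le y\le w$.

Fix $h\in\cE_n$. Let $\omega$ be a white noise on $\Lambda_{n+1}$, with expectation $\mathbf E$, and set $\phi^\pm=(\sC^\pm)^{1/2}\omega$. Then $\phi^-$ is the image by $\iota$ of a Gaussian field on $\Lambda_n$ with covariance $(L^-)^{-1}$. An invariant polynomial gives the same step function on this field and on its image.

\begin{lemma}\label{lem:wick}
For every polynomial $O$ on $V$ and every bounded function $f$,
\[\Big\|\int f\,O_{n+1}(\phi^+)-\int f\,O_n(\phi^-)\Big\|_{L^2(\mathbf E)}\lesssim\e^{\delta/4}.\]
\end{lemma}

\begin{proof}
By Propositions \ref{prop:local} and \ref{prop:compare}, $\|\sC^\pm(x,x)\|\le Cn$ and $\|\sC^+-\sC^-\|\le C\e^\delta$. Set $E^\pm(x)=\sC^\pm(x,x)-\kappa^\pm$. We claim that
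\begin{equation}\label{eq:diag}
\int\|E^+(x)-E^-(x)\|\,dx\lesssim\e^{\delta/4}.
\end{equation}
Let $s=\e^{-\delta/2}$, and define $\sC_s^\pm$ like $\sC^\pm$ with $L^\pm+s$ in place of $L^\pm$. Then $\sC^\pm=\sC_s^\pm+s\,\sC^\pm\sC_s^\pm$. All these covariances have trace at most $Cn$, so the last terms differ by $\tilde O(s\e^\delta)$ in trace norm. Their diagonals differ by $\tilde O(s\e^\delta)$ in $L^1$.

By Proposition \ref{prop:local}, $\sC_s^\pm(x,x)$ is within $\tilde O(s^{-1/2})$ of its free value. By \eqref{eq:heat}, there is a constant $c_*$ such that
\[(\Delta_0^\pm+t)^{-1}(x,x)=\kappa^\pm-\frac{\log t}{4\pi}+c_*+O(t^{-1}+\e\sqrt t)\qquad\text{for }1\le t\le\e^{-2}.\]
We apply this on each summand with $t=y+s$ and $t=y+\beta+s$, and obtain \eqref{eq:diag}.

Let us now Wick order each field with respect to its own covariance. At level $\pm$, the polynomial becomes $\sum_k\langle a_k(E^\pm(x)),\,:\!\phi^\pm(x)^{\otimes k}\!:\rangle$, where the $a_k$ are polynomial maps that depend only on $O$. The coefficients and the $L^2$ norms of the Wick powers are bounded by powers of $n$. By \eqref{eq:diag}, replacing $E^+$ by $E^-$ in the coefficients costs $\tilde O(\e^{\delta/4})$.

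The covariances between the two fields are the four operators $(\sC^\pm)^{1/2}(\sC^\pm)^{1/2}$, with independent signs. Their kernels are bounded by $Cn$, by the Cauchy--Schwarz inequality. They differ from one another by $\tilde O(\e^{\delta/2})$ in Hilbert--Schmidt norm, because $\Tr\sC^\pm\le Cn$ and
\begin{equation}\label{eq:sqrt}
\|(\sC^+)^{1/2}-(\sC^-)^{1/2}\|\le\|\sC^+-\sC^-\|^{1/2}\le C\e^{\delta/2}.
\end{equation}
By Wick's theorem, the second moment of the remaining difference in degree $k$ is the integral, against bounded multiples of the coefficients, of an alternating sum of the $k$-th tensor powers of these four kernels. It is therefore $\tilde O(\e^{\delta/2})$.
\end{proof}

\subsection{The full partition function}

Let $F$ be a function of the observables, with $|F|\le1$ and Lipschitz constant at most $1$. For a connection $h$ on $\Lambda_n$, set
\[Z_n^F(h)=\frac{\det D_h}{\det(D_0^*D_0+1)^{1/2}}\cdot\frac{\int F(\Xi_n)\,e^{-\cH_n(h,\phi)}d\phi}{\int e^{-\frac12\langle\phi,(\Delta_0+2)\phi\rangle}d\phi},\qquad Z_n=Z_n^1 .\]
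These are continuous functions of $h$, with $|Z_n^F|\le Z_n$ and $Z_n>0$. They do not depend on $N$ or on the action.

\begin{definition}
A random variable $Z\ge0$ is \emph{tame} at level $n$ if $\|Z\|_{L^p(\P_N)}\le\exp(C_pn^C)$ for all $p<\infty$, and $\P_N(Z\ge\exp(-Cn^C))\ge\frac34$.
\end{definition}

\begin{proposition}\label{prop:step}
The variable $Z_n$ is tame. If $\eta$ is small enough, there is a deterministic $z>0$ such that, overwhelmingly, for all $F$ as above,
\[|Z_{n+1}^F-zZ_n^F|\le CR^{-1}zZ_n .\]
\end{proposition}

\begin{proof}
The fermionic factor is controlled by Proposition \ref{prop:apriori}. For the Higgs factor, the assumption on $U$ gives $U_n(v)-\frac12\kappa_n\langle v,\cas_Vv\rangle\ge\frac12|v|^2-Cn^C$. We also have the diamagnetic inequality $\det(\Delta_h+1)\ge\det(\Delta_0+1)$ of \cite{BFS}. Indeed, up to a constant, $-\log\det(\Delta_h+1)$ is a sum of traces of holonomies of loops, with positive weights. With \eqref{eq:free}, this bounds the Higgs factor by $\exp(Cn^C)$.

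If $h$ is $n$-regular, the Gaussian field with covariance $(\Delta_h+n^7)^{-1}$ has pointwise variance at most $Cn$. Jensen's inequality for this field and Proposition \ref{prop:apriori}.2 bound the Higgs factor from below by $\exp(-Cn^C)$. By \eqref{eq:reg}, $Z_n$ is tame.

Set $\tilde U(v)=U(v)-\frac w2|v|^2$, $I^+=\int\tilde U_{n+1}(\phi^+)$ and $I^-=\int\tilde U_n(\phi^-)$. Up to deterministic factors, $Z_{n+1}^F$ and $Z_n^F$ are equal to
\[\det D^\pm\,(\det L^\pm)^{-1/2}\;\mathbf E\big[F(\Xi^\pm)e^{-I^\pm}\big],\]
where $\Xi^\pm$ are the observables of the two coupled fields. By Proposition \ref{prop:det} and Lemma \ref{lem:good}, it suffices to show that, for $h\in\cE_n$,
\begin{equation}\label{eq:nelson}
\mathbf E\big|F(\Xi^+)e^{-I^+}-F(\Xi^-)e^{-I^-}\big|\le CR^{-1}\,\mathbf E\big[e^{-I^-}\big].
\end{equation}

The difference $I^+-I^-$ and the coordinates of $\Xi^+-\Xi^-$ are polynomials in $\omega$, of degree at most some fixed $k$. Their $L^2$ norms are $\tilde O(\e^{\delta/4})$. This follows from \eqref{eq:compD} for the propagator, from \eqref{eq:sqrt} for the averaged Higgs field, and from Lemma \ref{lem:wick} for the others. For small $\eta$, these norms are at most $R^{-1}\e^{\delta/5}$.

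By hypercontractivity \cite{Simon}, the $L^p$ norm of a Gaussian polynomial of degree at most $k$ is at most $p^{k/2}$ times its $L^2$ norm. Take $p=\e^{-\delta/5k}$ in Markov's inequality. All the differences are then at most $1/R$, outside an event of probability at most $Ce^{-p}$. The complement of this event contributes at most the right-hand side of \eqref{eq:nelson}.

Since $U$ has degree at least $4$, we have $I^\pm\ge-C(w^2+n^C)\ge-CR^{22}$. Also $\mathbf E[I^-]\le CR^{22}$, so that $\mathbf E[e^{-I^-}]\ge\exp(-CR^{22})$ by Jensen's inequality. The exceptional event thus contributes at most $C\exp(CR^{22}-p)\,\mathbf E[e^{-I^-}]$. This proves \eqref{eq:nelson} if $22\eta<\delta/5k$.
\end{proof}

\section{Convergence}\label{sec:conv}

\subsection{From one step to the limit}

Norms are now taken in $L^p(\P_N)$, and we write $\hat Z=Z/\E_N[Z]$. For $Z=Z_N$, this is the density in Theorem \ref{thm:main}.

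\begin{lemma}\label{lem:abstract}
Let $Z,Z'$ be tame at level $n$, and let $|Y|\le Z$ and $|Y'|\le Z'$. Assume that, for a deterministic $z>0$, overwhelmingly
\[|Z'-zZ|+|Y'-zY|\le CR^{-1}zZ .\]
Then $\E_N[Z']=z\,\E_N[Z]\,(1+O(1/R))$ and, for $n$ larger than some $n_p$,
\[\Big\|\frac{Y'}{\E_N[Z']}-\frac Y{\E_N[Z]}\Big\|_p\le CR^{-1}\|\hat Z\|_p .\]
\end{lemma}

\begin{proof}
With positive probability, the assumed inequality holds and both $|\log Z|$ and $|\log Z'|$ are at most $Cn^C$. Hence $|\log z|\le Cn^C$. On the exceptional event we use the Cauchy--Schwarz inequality, and find
\[\|Y'/z-Y\|_p\le CR^{-1}\|Z\|_p+\exp\big(C_pn^C-R/2p\big).\]
Since $\|Z\|_p\ge\frac34\exp(-Cn^C)$ and $R=2^{\eta n}$, the first term dominates for $n\ge n_p$. The case $Y=Z$, $Y'=Z'$, $p=1$ gives the first assertion, and the second follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:step} and Lemma \ref{lem:abstract}, for $n_p\le n<N$,
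\[\|\hat Z_{n+1}-\hat Z_n\|_p\le C2^{-\eta n}\|\hat Z_n\|_p .\]
Tameness bounds $\|\hat Z_{n_p}\|_p$ uniformly in $N$, and the product $\prod(1+C2^{-\eta n})$ converges. Hence $\|\hat Z_n\|_p\le C_p$ for $n_p\le n\le N$, which proves 2.

For the heat kernel action, all the variables are defined under $\P$, and summing the inequality gives the convergence in $L^p$ with its rate. Moreover, $\hat Z_{n+1}/\hat Z_n=1+O(2^{-\eta n})$ overwhelmingly. By the Borel--Cantelli lemma, $\hat Z_n$ converges almost surely to a positive limit. This proves 3.

Let $\nu_{N,n}$ be the probability measure defined by $\int F\,d\nu_{N,n}=\E_N[Z_n^F]/\E_N[Z_n]$. The law of $\Xi_N$ under $\mu_N$ is $\nu_{N,N}$. We apply Lemma \ref{lem:abstract} with $Y=Z_n^F$, $Y'=Z_{n+1}^F$ and $p=1$, and sum over the levels. In the bounded Lipschitz distance, we get
\[\mathrm{dist}(\nu_{N,N},\nu_{N,n})\le C2^{-\eta n}.\]
For the heat kernel action, $\nu_{N,n}=\nu_n$ does not depend on $N$. So $(\nu_n)$ is a Cauchy sequence, and converges to a probability measure $\nu_\infty$. For any admissible action and fixed $n$, Lemma \ref{lem:YM}.3 gives $\nu_{N,n}\to\nu_n$ as $N\to\infty$. Letting $N$ and then $n$ tend to infinity, we obtain $\nu_{N,N}\to\nu_\infty$. This proves 1.
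\end{proof}

\subsection{Spectra}

\begin{proof}[Proof of Theorem \ref{thm:spec}]
Almost surely, for all large $n$, the event $\cE_n$ holds and $h^{(n)}$ is $n$-regular. By Lemma \ref{lem:gauge}, there is then a square of side of order $1/n$ and a gauge in which $|A|\le Cn^2$ on this square. Testing against $k$ bump functions with separated supports in it, we see that the $k$-th eigenvalue $\lambda_{k,n}$ of $K_{h^{(n)}}$ is at most $C_kn^4$.

For the Laplacian, \eqref{eq:compL} and the min-max principle give
\[\Big|\frac1{\lambda_{k,n+1}+1}-\frac1{\lambda_{k,n}+\beta+1}\Big|\le C\e_n^\delta,\]
so that $|\lambda_{k,n+1}-\lambda_{k,n}-\beta|\le C_kn^8\e_n^\delta$. This is summable, and $\kappa_n\cas=n\beta$. For the Dirac operator, the same argument applies with \eqref{eq:compD} and no shift. The bound \eqref{eq:compD} also shows that the inverses form a Cauchy sequence. Their limit has infinite rank because each $\lambda_{k,n}$ stays bounded.
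\end{proof}

\subsection{Forests}

\begin{proof}[Proof of Theorem \ref{thm:forest}]
Since $G$ is connected and $V$ has no invariant vector, the least eigenvalue $\cas_0$ of $\cas_V$ is positive. We may assume that $N$ is large. For $n\le N$, set
\[Z_n=\frac{\det\big(\Delta_{h^{(n)}}+(\kappa_N-\kappa_n)\cas_V\big)}{\det\big(\Delta_0+(\kappa_N-\kappa_n)\cas_V+1\big)},\]
where both operators act on $\Lambda_n$. We must estimate $\hat Z_N-1$.

By Proposition \ref{prop:apriori}, applied to each irreducible summand, $Z_n$ is tame. For $n=N$, we use here that $\Delta_{h^{(N)}}\ge c$ on $\cE_{N-1}$. Proposition \ref{prop:det} and Lemma \ref{lem:abstract} give, for $n_p\le n<N$,
\[\|\hat Z_{n+1}-\hat Z_n\|_p\le CR_n^{-1}\|\hat Z_n\|_p .\]

Let $n_*$ be the largest integer such that $R_{n_*}^{11}\le\frac12\kappa_N\cas_0$. It is of order $\log N$, so that $n_*\ge n_p$ and $(\kappa_N-\kappa_{n_*})\cas_V\ge R_{n_*}^{11}$. By Proposition \ref{prop:conc}, we can apply Lemma \ref{lem:abstract} at level $n_*$ to $Z=1$ and $Z'=Z_{n_*}$. This gives $\|\hat Z_{n_*}-1\|_p\le C/R_{n_*}$. Summing from $n_*$ to $N$, we find
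\[\|\hat Z_N-1\|_p\le C_p/R_{n_*}\le C_pN^{-1/11}.\qedhere\]
\end{proof}

\end{document}
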